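\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\pp{\mathfrak{p}}
\def\ia{\mathfrak{a}}
\def\ib{\mathfrak{b}}
\def\id{\mathfrak{d}}
\def\im{\mathfrak{m}}
\def\PP{\mathcal{P}}
\def\FF{\mathcal{F}}
\def\xx{\mathcal{X}}
\def\Nm{\mathrm{N}}
\def\GL{\mathrm{GL}}
\def\Gal{\mathrm{Gal}}
\def\Jac{\mathrm{Jac}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The number of abelian schemes over a ring of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ring of integers of a number field of discriminant $D$ can carry $\exp((\log D)^{1-o(1)})$ abelian schemes of any given relative dimension $g\geq 2$, no two of them geometrically isogenous. Under the generalised Riemann hypothesis the exponent $1$ is best possible. We also construct as many curves of a fixed genus with good reduction outside a single prime.
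\end{abstract}


\maketitle

\section{Introduction}

Intersection theory on arithmetic surfaces has its origin in Shafarevich's conjecture that only finitely many curves of given genus have prescribed bad fibres. This was proved by Parshin and Arakelov for non-isotrivial families over a complex curve \cite{pa}, \cite{ar}, and by Faltings over number fields \cite{fa}. Individual arithmetic surfaces with few bad fibres can be written down and their invariants computed, as in de Jong's paper \cite{dj}. Much less is known about how large the finite sets in Faltings' theorem can be. Here we show that they can be almost as large as a power of the discriminant of the ground field, even if no bad reduction is allowed.

Let $K$ be a number field, and $D_K$ the absolute value of its discriminant. Consider the abelian varieties of dimension $g$ over $K$ with good reduction everywhere, and let $N_g(K)$ be the number of their isogeny classes \emph{over $\overline K$}. Twists and isogenous copies of one variety are thus counted only once. Fontaine \cite{fo} and Abrashkin proved that $N_g(\qq)=0$, and further fields with this property are given in \cite{bk}. Our main result concerns the opposite extreme.

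\begin{theorem} \label{main}
Let $g\geq 2$ and $\varepsilon>0$. Put $\kappa=2$ if $g\leq 3$, and $\kappa=1$ if $g\geq 4$. There are infinitely many number fields $K$ with
\[ \log N_g(K)\geq \frac{\log D_K}{(\log\log D_K)^{\kappa+\varepsilon}} \, . \]
\end{theorem}

For $g=4$ the varieties are Jacobians of curves $y^5=f(x)$ with $f$ a cubic. For $g=2$ they are Prym surfaces of plane quartics. These curves may themselves degenerate at many primes. In our second result the curves are smooth away from one prime.

\begin{theorem} \label{curves}
Let $g=20481$ and $\varepsilon>0$. There are infinitely many number fields $K$ with the following two properties. There is exactly one prime of $K$ above $2$, and its norm is $4$. There are at least
\[ \exp\left( \frac{\log D_K}{(\log\log D_K)^{2+\varepsilon}} \right) \]
curves of genus $g$ over $K$, pairwise non-isomorphic over $\overline K$, with good reduction at all other primes.
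\end{theorem}

Both theorems are unconditional. To measure the strength of Theorem \ref{main} we add an upper bound, which comes from Faltings' argument and the effective Chebotarev theorem.

\begin{theorem} \label{upper}
Assume the Riemann hypothesis for Dedekind zeta functions. Then $N_g(K)\leq \exp(c_g\log D_K\log\log D_K)$ for every $K\neq\qq$, with $c_g$ depending only on $g$. Consequently, for every $g\geq 2$,
\[ \limsup_{D_K\to\infty}\ \frac{\log\log (N_g(K)+2)}{\log\log D_K}=1 \, . \]
\end{theorem}

The closest earlier lower bounds that we know of concern the $S$-unit equation over $\qq$. Erd\H{o}s, Stewart and Tijdeman \cite{est} found sets of $s$ primes for which it has $\exp(s^{1/2-\varepsilon})$ solutions. Konyagin and Soundararajan \cite{ks} raised $1/2$ to $2-\sqrt2$. Using their solutions in the last step of our proof would give $2-\sqrt 2$ in place of $1$ as a lower bound for the limit above.

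Our construction starts from a field of large degree with many primes of small norm. For a great many products of these primes we find a polynomial whose discriminant is that product times a cofactor. The cofactors are so small that many of them must coincide. The resulting abelian varieties are then all smooth outside one moderate set of primes. They have potentially good reduction everywhere, and a single extension of bounded degree makes enough of them smooth at once.

We do not obtain a fixed power $D_K^c$. The natural way to try is to start from a Golod--Shafarevich tower in which the primes up to $z$ have residue degree at most two. However, the logarithm of the root discriminant in the usual construction is $z^{1/2+o(1)}$, and our method needs an exponent below $1/2$. We also leave open the case $g=1$ of Theorem \ref{main}, and whether the prime above $2$ can be removed from Theorem \ref{curves}.

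Section \ref{proofs} contains the construction and the proof of Theorem \ref{main}. In Section \ref{surfaces} we apply the construction to Kodaira--Parshin covers and deduce Theorem \ref{curves}. Theorem \ref{upper} is proved in Section \ref{bound}.

Several ideas are taken from elsewhere. The selection of a popular cofactor comes from \cite{est} and \cite{ks}. The use of fields of large degree with many small primes was suggested by the disproof of the unit distance conjecture, see \cite{al} and \cite{sa}. Cubic extensions are obtained from units as in Scholz's reflection theorem. The family of genus $4$ is one of those of de Jong and Noot \cite{dn}, and the Prym surfaces were studied by Petkova and Shiga and by Laga and Shnidman \cite{ls}.

\section{Proofs} \label{proofs}

We begin with some estimates that are uniform in the number field $K$. Write $n=[K:\qq]$ and $D=D_K$, and let $\sigma$ run through the $n$ complex embeddings of $K$. The absolute norm is denoted by $\Nm$. For a finite set $T$ of primes we put $\deg T=\sum_{\pp\in T}\log\Nm\pp$.

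We shall use Banaszczyk's transference theorem \cite{ba}: if the dual of a euclidean lattice of rank $n$ has no non-zero vector shorter than $\lambda$, then all successive minima of the lattice are at most $n/\lambda$, and its covering radius is at most $n/(2\lambda)$.

\begin{lemma} \label{basic}
\begin{itemize}
\item[(i)] Every ideal class contains an integral ideal of norm at most $\sqrt D$.
\item[(ii)] For every $\eta>0$ there are at most $B^{1+\eta}(1+1/\eta)^n$ non-zero integral ideals of norm at most $B$. In particular the class number is at most $2^nD$.
\item[(iii)] Let $\ia$ be a non-zero integral ideal, and let $r_\sigma=r_{\bar\sigma}$ be positive numbers with $\prod r_\sigma\geq n^nD\,\Nm\ia$. Then every residue class modulo $\ia$ contains an element $x$ with $|\sigma x|\leq r_\sigma$ for all $\sigma$.
\item[(iv)] For every non-empty finite set $T$ of primes there is $w\in O_K$ with $v_\pp(w)=1$ for all $\pp\in T$ and $\log|\Nm w|\leq n\log n+\log D+2\deg T$.
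\item[(v)] If $F/K$ has degree at most $d$ and is unramified at the primes outside $T$, then $\log D_F\ll_d n+\log D+\deg T$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is Minkowski's bound. For (ii), the number of ideals is at most $B^{1+\eta}\zeta_K(1+\eta)$, and $\zeta_K(1+\eta)\leq\zeta(1+\eta)^n$.

For (iii), give $K\otimes\rr$ the square norm $\sum|\sigma x|^2/r_\sigma^2$. Under the trace pairing, a non-zero vector $x'$ of the lattice dual to $\ia$ satisfies $|\Nm x'|\geq (D\,\Nm\ia)^{-1}$. Its square norm $\sum r_\sigma^2|\sigma x'|^2$ is at least $n^3$, by the inequality of the means. So $\ia$ has covering radius less than $1$. Part (iv) follows by applying (iii) to $\ia=\prod_{\pp\in T}\pp^2$.

Part (v) follows from Hensel's bound: at a prime $\mathfrak P$ of ramification index $e$, the different has valuation at most $e-1+v_{\mathfrak P}(e)$.
\end{proof}

Next we choose the ground field. Let $k=\qq(\sqrt{-3})$, and let $K$ be the ring class field of $k$ of conductor $2^m$, with $m$ large. We need the following facts, see \cite{cox}, \S\S7--9. The extension $K/k$ is abelian of degree $2^{m-1}$ and of conductor dividing $2^m$. Hence $n=2^m$, and the conductor-discriminant formula gives $D\leq 3^{n/2}n^n$. Since $k$ has class number one, its prime $2O_k$ is totally ramified in $K$. Finally, if an odd prime number $p$ is inert in $k$, then $pO_k$ splits completely in $K$.

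Fix $\kappa\in\{1,2\}$ and $\varepsilon>0$. Choose real numbers $\alpha,\beta$ with
\begin{equation} \label{parameters}
0<\alpha<\frac1{\kappa+1} \, ,\qquad \alpha\beta>1 \, ,\qquad (1-\alpha)\beta<\kappa+\varepsilon \, .
\end{equation}
This is possible with $\alpha$ close to $1/(\kappa+1)$ and $\beta$ close to $1/\alpha$. Put
\[ z=(\log n)^\beta \, ,\qquad t=\lfloor nz^\alpha\rfloor \, ,\qquad Z=z^t \, . \]
Asymptotic notation refers to $m\to\infty$. Since $n\log n=o(t)$, every quantity of size $\exp(O(t+n\log n))$ is $Z^{o(1)}$. This applies in particular to $D$. By Lemma \ref{basic}(ii), for fixed $c\geq0$ there are at most $Z^{c+o(1)}$ integral ideals of norm at most $Z^{c+o(1)}$.

Let $\PP$ be the set of primes of $K$ above the prime numbers $p\equiv5\bmod 12$ with $z/2<p\leq z$. Above each such $p$ there are $n/2$ primes, each of norm $p^2$. Hence
\[ \#\PP\asymp nz/\log z \, ,\qquad \deg\PP\ll nz \, . \]
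The element $\sqrt{-3}$ is a non-square modulo every $\pp\in\PP$, because its norm $3$ is a non-square modulo $p$. For $I\subset\PP$ put $\im_I=\prod_{\pp\in I}\pp$. If $j\in\{1,2\}$ and $u\geq\#\PP/4$, then
\begin{equation} \label{binomial}
\binom{u}{jt}\geq\left(\frac u{jt}\right)^{jt}\geq Z^{j(1-\alpha)-o(1)} \, .
\end{equation}

We work with two kinds of polynomials $f\in O_K[x]$.
\begin{itemize}
\item For $\kappa=1$ we take $f$ monic, irreducible and cubic. We let $\Delta(f)$ be its discriminant and $\lambda(f)$ the $j$-invariant of $y^2=f(x)$.
\item For $\kappa=2$ we take $f=x^4+2ax^2+b$ with $\Delta(f):=b(a^2-b)$ non-zero. We put $\lambda(f)=(a^2-b)/b$.
\end{itemize}
The next proposition is the main step.

\begin{proposition} \label{crux}
There is $\gamma>0$ such that the following holds for all large $m$. There are a finite set $S$ of primes of $K$, containing those above $30$ and with $\deg S\ll\log Z$, and a set $\FF$ of at least $Z^\gamma$ polynomials as above, such that:
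\begin{itemize}
\item[(i)] $v_\pp(\Delta(f))\leq1$ for all $f\in\FF$ and $\pp\notin S$;
\item[(ii)] the sets $\Sigma(f)=\{\pp\notin S: v_\pp(\Delta(f))=1\}$ are pairwise distinct subsets of $\PP$;
\item[(iii)] the numbers $\lambda(f)$ are pairwise distinct.
\end{itemize}
\end{proposition}

\begin{proof}
Let $I\subset\PP$ have at least $t$ elements. By Lemma \ref{basic}(i) there is $b\in O_K$ with
\begin{equation} \label{defb}
bO_K=\im_I\ib \, ,\qquad \ib\subset O_K \, ,\qquad \Nm\ib\leq Z^{o(1)} \, .
\end{equation}
Any such $b$ is a non-square, as otherwise $\im_I$ would divide $\ib$.

\emph{The case $\kappa=1$.} Let $\#I=t$ and put $L=K(\sqrt b)$. Since $K$ is totally complex, the group $U$ of units of $L$ with norm $1$ in $K$ has rank $n/2$. Choose $u\in U\setminus U^3$. Then $u$ is not a cube in $L$. Indeed, a cube root would be a unit with relative norm in $\mu_3$, and multiplying it by a suitable element of $\mu_3\subset K$ would move it into $U$.

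The conjugate of $u$ over $K$ is $u^{-1}$. So $L(u^{1/3})/K$ is Galois with group $S_3$, and $L(u^{1/3})/L$ is unramified outside $3$. Let $F$ be a cubic subextension and $\id$ its discriminant over $K$. At a prime $\pp\nmid6$ the inertia group has order $1$ or $2$ according as $v_\pp(b)$ is even or odd, and accordingly $v_\pp(\id)$ is $0$ or $1$. The part of $\id$ above $6$ divides $6^6$ by Hensel's bound. Therefore
\[ \Nm\id\leq 6^{6n}|\Nm b|\leq Z^{2+o(1)} \, . \]

Give $F\otimes\rr$ the square norm $\sum_\tau|\tau x|^2$, where $\tau$ runs through the complex embeddings of $F$. The lattice $O_F$ has covolume $D^{3/2}(\Nm\id)^{1/2}$. Its primitive sublattice $O_K$ has covolume $3^{n/2}D^{1/2}$. So the projection of $O_F$ to the orthogonal complement of $K\otimes\rr$ is a lattice of rank $2n$ and covolume at most $D(\Nm\id)^{1/2}$. By Minkowski's theorem there is $\theta\in O_F\setminus K$ with
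\[ |\tau\theta-\tau'\theta|\leq 2\sqrt{2n}\,\bigl(D(\Nm\id)^{1/2}\bigr)^{1/(2n)} \]
whenever $\tau$ and $\tau'$ agree on $K$. The minimal polynomial $f$ of $\theta$ over $K$ then satisfies $|\Nm\Delta(f)|\leq(8n)^{3n}D^3(\Nm\id)^{3/2}$. Now $\Delta(f)O_K=\id\ia^2$ with $\ia$ integral, and we find
\[ \Nm\ia\leq (8n)^{3n/2}D^{3/2}(\Nm\id)^{1/4}\leq Z^{1/2+o(1)} \, . \]

There are at least $Z^{1-\alpha-o(1)}$ sets $I$ by (\ref{binomial}), and at most $Z^{1/2+o(1)}$ pairs $(\ia,\ib)$. Hence one pair occurs for at least $Z^{1/2-\alpha-o(1)}$ sets $I$. Keep only these sets, and let $S$ consist of the primes dividing $30\ia\ib$. Then (i) holds, and $\Sigma(f)=I\setminus S$.

\emph{The case $\kappa=2$.} Divide $\PP$ into two sets $\PP_1,\PP_2$ of equal size. Let $I\subset\PP_1$ have $2t$ elements, and take $b$ as in (\ref{defb}). Modulo each prime of $\PP_2$, at least one of $b$ and $b\sqrt{-3}$ is a square. Replacing $b$ by $b\sqrt{-3}$ preserves (\ref{defb}). So we may assume that $b$ is a square modulo at least half of the primes of $\PP_2$.

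Let $J$ be any set of $t$ of these primes, and put $R=(4^tn^nD)^{1/n}$. The numbers $r_\sigma=R|\sigma b|^{1/2}$ satisfy
\[ \prod_\sigma r_\sigma\geq 4^tn^nD\,(z/2)^{2t}\geq n^nD\,\Nm\im_J \, . \]
By Lemma \ref{basic}(iii) there is $a\in O_K$ with $a^2\equiv b\bmod\im_J$ and $|\sigma a|\leq r_\sigma$ for all $\sigma$. We have $a^2\neq b$, and
\[ |\Nm(a^2-b)|\leq(2R^2)^n|\Nm b|\leq Z^{4+o(1)} \, . \]
Thus $(a^2-b)O_K=\im_J\ia$ with $\ia$ integral and $\Nm\ia\leq Z^{2+o(1)}$. Put $f=x^4+2ax^2+b$.

There are at least $Z^{3(1-\alpha)-o(1)}$ pairs $(I,J)$ by (\ref{binomial}). Hence one pair $(\ia,\ib)$ occurs for at least $Z^{1-3\alpha-o(1)}$ of them. Keep only these, and let $S$ again consist of the primes dividing $30\ia\ib$. Then (i) holds, and $\Sigma(f)=(I\cup J)\setminus S$.

\emph{End of the proof.} In both cases $\deg S\ll\log Z$, so that $\#(S\cap\PP)=O(t)$. A given set $\Sigma(f)$ therefore arises from at most $2^{O(t)}=Z^{o(1)}$ of the sets $I$, or of the pairs $(I,J)$. Keeping one polynomial for each set $\Sigma(f)$ gives (ii), with any positive $\gamma<1/(\kappa+1)-\alpha$.

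For (iii) we check that $\lambda(f)$ determines $\Sigma(f)$. If $\kappa=2$, then $\Sigma(f)$ is the set of $\pp\notin S$ at which $\lambda(f)$ is not a unit. If $\kappa=1$, translate $f$ to the form $x^3+px+q$. Then $q\neq0$ by irreducibility, and $\lambda(f)-1728=(216q)^2/\Delta(f)$. So $\Sigma(f)$ is the set of $\pp\notin S$ at which $\lambda(f)-1728$ has odd valuation.
\end{proof}

We now attach abelian varieties to these polynomials. Put $\ell=5$ if $\kappa=1$, and $\ell=3$ if $\kappa=2$. Let $X_f$ be the smooth projective curve $y^\ell=f(x)$. For $\kappa=1$ it has genus $4$, and we put $A_f=\Jac(X_f)$. For $\kappa=2$ it has genus $3$ and is a double cover of the elliptic curve $E_f:y^3=u^2+2au+b$, and we let $A_f$ be the Prym surface. In both cases $A_f$ has dimension $d=\ell-1$, and $\zz[\zeta_\ell]$ acts on it over $K(\zeta_\ell)$. It has good reduction outside $S\cup\Sigma(f)$, because $X_f$ does.

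The prime $2$ is inert in $\qq(\zeta_\ell)$. So the rational Tate module $V_2(A_f)$ is a vector space of dimension two over the field $\mathbb E=\qq_2(\zeta_\ell)$.

\begin{lemma} \label{potential}
The variety $A_f$ has potentially good reduction everywhere.
\end{lemma}

\begin{proof}
Pass to a local field over which $A_f$ is semi-stable and all its endomorphisms are defined. Let $\Lambda$ be the character group of the toric part of the reduction. It has rank at most $d$, and the endomorphism algebra acts on $\Lambda\otimes\qq$. For $\kappa=2$ this algebra contains the quaternion division algebra of discriminant $6$, by \cite{ls}, \S1.1. Hence $\Lambda=0$.

For $\kappa=1$, suppose that $\Lambda\neq0$. Then $\Lambda\otimes\qq$ has dimension one over $\qq(\zeta_5)$, and the reduction is purely toric. By rigid uniformisation, each non-trivial character of $\mu_5$ then occurs exactly once in the space of holomorphic differentials. But $dx/y^4$ and $x\,dx/y^4$ are holomorphic on $X_f$ and have the same character.
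\end{proof}

\begin{lemma} \label{inertia}
For $\pp\in\Sigma(f)$, the invariants of the inertia group at $\pp$ form an $\mathbb E$-line in $V_2(A_f)$.
\end{lemma}

\begin{proof}
Inertia acts $\mathbb E$-linearly since $\pp\nmid\ell$. So it suffices to show that the invariants have dimension $d$ over $\qq_2$. Work over the strict henselisation at $\pp$, and let $\xx$ be the normalisation of the projective $x$-line in the function field of $X_f$. Its special fibre is integral, and is smooth away from the multiple roots of $f$ modulo $\pp$.

Since $v_\pp(\Delta(f))=1$, these roots are double. Near each of them $\xx$ has an equation $y^\ell=\epsilon s^2+\pi$, with $s$ a local coordinate on the line, $\epsilon$ a unit and $\pi$ a unit multiple of a uniformiser. Thus $\xx$ is regular and its special fibre is unibranch. By \cite{blr}, \S9.5, the inertia invariants in $V_2(\Jac(X_f))$ have dimension $2g'$, where $g'$ is the genus of the normalised special fibre.

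For $\kappa=1$ this normalisation is a cyclic quintic cover of the line with three branch points. So $g'=2$, as required.

For $\kappa=2$ the element $a$ is a unit at $\pp$. If $\pp\mid b$, the reduction is $y^3=x^2(x^2+2a)$. Then $g'=2$, and $E_f$ has good reduction. If $\pp\mid a^2-b$, the reduction is $y^3=(x^2+a)^2$. Then $g'=1$, and $E_f$ has additive reduction. Since $\Jac(X_f)$ is isogenous to $A_f\times E_f$, the invariants in $V_2(A_f)$ have dimension $2$ either way.
\end{proof}

\begin{proposition} \label{isogeny}
After removing $n^{O(1)}$ elements of $\FF$, the varieties $A_f$ are pairwise non-isogenous over $\overline K$.
\end{proposition}

\begin{proof}
We remove those $f$ for which $A_f$ has complex multiplication over $\overline K$. For such $f$ the Jacobian of $X_f$ is a CM point, of degree at most $n$, in the moduli space of principally polarised abelian varieties of dimension $3$ or $4$.

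There are $n^{O(1)}$ such points. Indeed, by Tsimerman \cite{ts}, \S5, the discriminant of the centre of the endomorphism ring of a CM point is polynomially bounded in its degree. By \cite{pt}, Theorem 3.1, its Siegel reduced period matrix has height polynomially bounded in this discriminant, and the entries of that matrix have bounded degree.

By Torelli's theorem such a point determines $X_f$ over $\overline K$. The curve in turn determines $\lambda(f)$ up to boundedly many possibilities: choosing the group $\mu_\ell$ among its automorphisms, and the point $\infty$ among the branch points, determines the roots of $f$ up to an affine substitution. By Proposition \ref{crux}(iii) we have therefore removed only $n^{O(1)}$ polynomials.

Suppose now that $f\neq f'$ remain, and that $A_f$ and $A_{f'}$ are isogenous over a finite Galois extension $K_1$ of $K$. We may assume that $\zeta_\ell\in K_1$, and that there is a prime $\pp\in\Sigma(f)\setminus\Sigma(f')$. The isogeny identifies the two rational Tate modules, in such a way that the Galois representations $\rho$ and $\rho'$ agree on the normal subgroup $H=\Gal(\overline K/K_1)$. For $s$ in the inertia group at $\pp$ we have $\rho'(s)=1$. Hence for $h\in H$,
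\[ \rho(s)\rho(h)\rho(s)^{-1}=\rho'(shs^{-1})=\rho'(h)=\rho(h) \, . \]
By Lemma \ref{inertia} we can choose $s$ so that $\rho(s)\in\GL_2(\mathbb E)$ is not a scalar. Its centraliser is then commutative, so $\rho(H)$ is commutative. By Faltings' theorems on semi-simplicity and endomorphisms \cite{fa}, the variety $A_f$ has complex multiplication. This is a contradiction.
\end{proof}

It remains to remove the bad reduction. We use Raynaud's criterion (\cite{sga7}, IX.4.7): an abelian variety is semi-stable at a prime if its $r$-torsion is unramified there for some $r\geq3$ prime to the residue characteristic.

\begin{lemma} \label{absorb}
There is an extension $K'/K$ with $\log D_{K'}\ll nz$ over which a proportion at least $e^{-O(n)}$ of the varieties $A_f$ have good reduction everywhere.
\end{lemma}

\begin{proof}
Let $M$ be the order of $\GL_{2d}(\zz/12\zz)$, and let $\pp\mid M$ lie above $p$. A Galois extension of $K_\pp$ of degree dividing $M$ is a tower of boundedly many cyclic extensions of prime degree. By local class field theory there are at most $\exp(O([K_\pp:\qq_p]))$ such extensions. The local degrees above $p$ add up to $n$. So for a proportion $e^{-O(n)}$ of the polynomials, the fields $K_\pp(A_f[12])$ with $\pp\mid M$ do not depend on $f$. Keep only these polynomials, and let $f_0$ be one of them.

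Let $T$ consist of $\PP$, $S$ and the primes above $M$. As $\log Z\leq nz^\alpha\log z$, we have $\deg T\ll nz$. Take $w$ as in Lemma \ref{basic}(iv), and put
\[ K'=K(A_{f_0}[12],w^{1/M}) \, . \]
This extension has degree at most $M^2$ and is unramified outside $w$. So $\log D_{K'}\ll nz$ by Lemma \ref{basic}(v).

At a prime of $K'$ above $M$, all points of $A_f[12]$ are locally rational. At a prime $\pp\in T$ not dividing $M$, inertia acts on $A_f[12]$ through a tame quotient of order dividing $M$. Since $v_\pp(w)=1$, this action becomes trivial over $K'$ by Abhyankar's lemma. Outside $T$ the reduction was already good. Hence $A_f$ is semi-stable over $K'$, and by Lemma \ref{potential} it has good reduction everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\kappa$ as in the theorem, so that $d\leq g$. Apply Proposition \ref{crux}, then Proposition \ref{isogeny}, and then Lemma \ref{absorb} to the remaining polynomials. For large $m$ we obtain $N_d(K')\geq Z^{\gamma/2}$.

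Fix an elliptic curve $E_0$ with good reduction everywhere over some number field, and replace $K'$ by its compositum with that field. The bound $\log D_{K'}\leq Cnz$ still holds, for a constant $C\geq1$. The products $A_f\times E_0^{g-d}$ are pairwise non-isogenous over $\overline K$ by Poincar\'e reducibility. Hence
\[ \log N_g(K')\geq\tfrac12\gamma\, t\log z\geq nz^\alpha \]
for large $m$. On the other hand $D_{K'}\to\infty$, and $x/(\log x)^{\kappa+\varepsilon}$ is increasing for large $x$. By the last condition in (\ref{parameters}) we get, for large $m$,
\begin{equation} \label{final}
\frac{\log D_{K'}}{(\log\log D_{K'})^{\kappa+\varepsilon}}\leq\frac{Cnz}{(\log n)^{\kappa+\varepsilon}}\leq nz^\alpha \, .
\end{equation}
So the fields $K'$ have the required property.
\end{proof}

\section{Application to arithmetic surfaces} \label{surfaces}

A polynomial $x^4+2ax^2+b$ gives a rational point on a twist of one fixed curve of genus $2$. Following Kodaira and Parshin \cite{pa}, we take a cover branched at that point alone.

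We use two consequences of Grothendieck's specialisation theorem (\cite{sga1}, XIII) for a smooth proper curve with a section, over a discrete valuation ring of odd residue characteristic. First, a Galois cover of the geometric generic fibre of $2$-power degree, branched only along the section, has potentially good reduction. Second, inertia acts trivially on the geometric pro-$2$ fundamental group of the complement of the section, if the base point is a second section disjoint from the first.

\begin{proof}[Proof of Theorem \ref{curves}]
Apply Proposition \ref{crux} with $\kappa=2$. For $f=x^4+2ax^2+b$ in $\FF$ put $c=a^2-b$, and consider the curve of genus $2$
\[ Y_f\,:\ y^2=x(cx^4+b) \]
with its $K$-rational points $Q=(1,a)$ and $\infty$. Over $\overline K$, a scaling of the coordinates identifies $Y_f$ with the curve $Y:y^2=x(x^4+1)$, which has good reduction outside $2$. The image $Q'$ of $Q$ satisfies $x(Q')^4=c/b=\lambda(f)$.

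Let $\Pi$ be the geometric pro-$2$ fundamental group of $Y_f\setminus\{Q\}$ with base point $\infty$. It is free on generators $x_1,\ldots,x_4$, and $[x_1,x_2][x_3,x_4]$ generates an inertia group at $Q$. Consider the closed characteristic subgroups
\[ \Pi_1=\Pi^2[\Pi,\Pi] \, ,\qquad \Pi_2=\Pi_1^2[\Pi,\Pi_1] \, . \]
The group $\Pi_1/\Pi_2$ is elementary abelian, with a basis formed by the four squares $x_i^2$ and the six commutators $[x_i,x_j]$ with $i<j$. So $\Pi/\Pi_2$ has order $2^{14}$, and inertia at $Q$ has order $2$ in it.

The group $G=\Gal(\overline K/K)$ acts on $\Pi$ by means of the rational base point. The subgroup $\Pi_2\rtimes G$ defines a geometrically connected cover $C_f\to Y_f$ over $K$, branched exactly at $Q$. Its genus $g$ satisfies $2g-2=2^{14}(2+\frac12)$, so $g=20481$. The curve $C_f$ has potentially good reduction at every odd prime, since $Y$ has good reduction there and $Q'$ extends to a section.

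The action of $G$ on $\Pi/\Pi_1=\Jac(Y_f)[2]$ factors through the Galois group of $cx^4+b$, which is a $2$-group. The automorphisms of $\Pi$ that are trivial on the Frattini quotient $\Pi/\Pi_1$ form a pro-$2$ group. So $G$ acts on $\Pi$ through a pro-$2$ group. Put $T=\PP\cup S$. Outside $T$ the curve $Y_f$ has good reduction and the sections $Q$ and $\infty$ are disjoint, so the action is unramified there.

Now $\Jac(C_f)[4]$ is a $G$-equivariant quotient of $\Pi_2$. Hence its field of definition is unramified outside $T$, and its degree divides the largest power $M$ of $2$ that divides the order of $\GL_{2g}(\zz/4\zz)$.

Take $w$ as in Lemma \ref{basic}(iv) for the set $T$, and put $K'=K(w^{1/M})$. As before $\log D_{K'}\ll nz$. The unique prime of $K$ above $2$ has norm $4$ and lies in $T$, so it is totally ramified in $K'$. Thus $K'$ has the first property in the theorem.

By Abhyankar's lemma, $\Jac(C_f)[4]$ is unramified at all odd primes of $K'$. At these primes $\Jac(C_f)$ is therefore semi-stable, and so $C_f$ has stable reduction by \cite{dm}, Theorem 2.4. Since the reduction is potentially good, it is good.

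Finally we count isomorphism classes. The number of non-constant maps from a curve of genus $g$ to $Y$ is bounded in terms of $g$ alone \cite{ka}. One of the maps from $C_f$ to $Y$ has $Q'$ as its only branch point, and $Q'$ determines $\lambda(f)$. By Proposition \ref{crux}(iii), the curves $C_f$ fall into $\gg Z^\gamma$ classes over $\overline K$. The theorem now follows from (\ref{final}).
\end{proof}

\section{An upper bound} \label{bound}

In this section $K\neq\qq$ is an arbitrary number field, of degree $n$ and absolute discriminant $D$. Minkowski's inequality gives $n\ll\log D$. By Lemma \ref{basic}(v), an extension $F/K$ of degree at most $d$, unramified at all odd primes, has $\log D_F\ll_d\log D$. We need Hermite's theorem in a form that is uniform in $n$.

\begin{lemma} \label{hermite}
There are at most $D^{O_d(1)}$ such extensions.
\end{lemma}

\begin{proof}
First, at most $e^{O(H+n)}$ elements $x\in O_K$ satisfy $\sum_\sigma\log^+|\sigma x|\leq H$. To see this, let $k_\sigma\geq0$ be the least integer with $|\sigma x|\leq2^{k_\sigma}$. Then $\sum k_\sigma\leq 2H+n$, so there are $e^{O(H+n)}$ possible tuples $(k_\sigma)$. Distinct integers differ by at least $1$ at some embedding. Comparing volumes, each tuple arises from at most $\prod(2^{k_\sigma+1}+1)\leq e^{O(H+n)}$ elements.

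Now let $N=[F:\qq]$, and give $F\otimes\rr$ the square norm $\sum_\tau|\tau x|^2$. Non-zero vectors in the inverse different have length at least $\sqrt N D_F^{-1/N}$. By transference, $F$ is spanned over $\qq$ by integers $\theta$ of length at most $\sqrt N D_F^{1/N}$, and at most $d$ of them generate $F$ over $K$. By concavity of the logarithm,
\[ \sum_\tau\log^+|\tau\theta|\leq\tfrac N2\log\bigl(1+D_F^{2/N}\bigr)\ll_d\log D \, . \]
So the coefficients $x$ of the characteristic polynomial of $\theta$ over $K$ satisfy $\sum_\sigma\log^+|\sigma x|\ll_d\log D$. By the first paragraph there are $D^{O_d(1)}$ possibilities for $\theta$, and hence for $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
We bound the number of isogeny classes over $K$, which is at least $N_g(K)$. Implied constants depend only on $g$.

Let $A,A'$ have dimension $g$ and good reduction everywhere. The proof of Satz 5 in \cite{fa} gives a Galois extension $F/K$ of degree at most $2^{8g^2}$, unramified at the odd primes, with the following property. If the Frobenius traces of $A$ and $A'$ agree on a set of odd primes representing all conjugacy classes of $\Gal(F/K)$, then $A$ and $A'$ are isogenous.

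Under the Riemann hypothesis, the number of primes of norm at most $x$ in a conjugacy class of density $\delta$ is
\[ \delta\left(\mathrm{Li}(x)+O\bigl(x^{1/2}(\log D_F+[F:\qq]\log x)\bigr)\right) , \]
see \cite{se}, Th\'eor\`eme 4. Take $x=C(\log D)^3$ with $C$ large in terms of $g$. Then this number exceeds $n$, so every class is represented by an odd prime of norm at most $x$. The traces at these primes are integers of absolute value at most $2g\sqrt x$. Hence the isogeny class of $A$ is determined by the Galois module $A[2^r]$, where $r$ is least with $2^r>4g\sqrt x$. Note that $r\ll\log\log D$.

By Lemma \ref{hermite} there are $D^{O(1)}$ possibilities for the field $L=K(A[2])$. Fix one, and let $L_2$ be the maximal pro-$2$ extension of $L$ unramified at the odd primes. By Kummer theory, $\Gal(L_2/L)$ is topologically generated by at most $2[L:\qq]+\log_2h_L$ elements, where $h_L$ is the class number. By Lemma \ref{basic}(ii) this is $O(\log D)$. So $\Gal(L_2/K)$ also has $O(\log D)$ generators.

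The Galois action on $A[2^r]$ factors through $\Gal(L_2/K)$, and this group has at most $\exp(O(r\log D))$ homomorphisms to $\GL_{2g}(\zz/2^r\zz)$. This proves the upper bound. The value of the upper limit follows by comparing it with Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{al} N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang, M. M. Wood, \emph{Remarks on the disproof of the unit distance conjecture}. arXiv:2605.20695.

\bibitem{ar} S. Y. Arakelov, \emph{Families of algebraic curves with fixed degeneracies}. Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971), 1269--1293.

\bibitem{ba} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}. Math. Ann. 296 (1993), 625--635.

\bibitem{blr} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}. Springer, 1990.

\bibitem{bk} A. Brumer, K. Kramer, \emph{Fields with no everywhere good abelian varieties}. arXiv:2603.17708.

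\bibitem{cox} D. A. Cox, \emph{Primes of the form $x^2+ny^2$}. Wiley, 1989.

\bibitem{dm} P. Deligne, D. Mumford, \emph{The irreducibility of the space of curves of given genus}. Publ. Math. IH\'ES 36 (1969), 75--109.

\bibitem{est} P. Erd\H{o}s, C. L. Stewart, R. Tijdeman, \emph{Some diophantine equations with many solutions}. Compositio Math. 66 (1988), 37--56.

\bibitem{fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}. Invent. Math. 73 (1983), 349--366.

\bibitem{fo} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\zz$}. Invent. Math. 81 (1985), 515--538.

\bibitem{sga1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}. Lecture Notes in Math. 224, Springer, 1971.

\bibitem{sga7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}. Lecture Notes in Math. 288, Springer, 1972.

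\bibitem{dn} A. J. de Jong, R. Noot, \emph{Jacobians with complex multiplication}. In: Arithmetic algebraic geometry (Texel, 1989), Progr. Math. 89, Birkh\"auser, 1991, 177--192.

\bibitem{dj} R. de Jong, \emph{Arakelov invariants of Riemann surfaces}. Doc. Math. 10 (2005), 311--329.

\bibitem{ka} E. Kani, \emph{Bounds on the number of non-rational subfields of a function field}. Invent. Math. 85 (1986), 185--198.

\bibitem{ks} S. Konyagin, K. Soundararajan, \emph{Two $S$-unit equations with many solutions}. J. Number Theory 124 (2007), 193--199.

\bibitem{ls} J. Laga, A. Shnidman, \emph{The geometry and arithmetic of bielliptic Picard curves}. arXiv:2308.15297.

\bibitem{pa} A. N. Parshin, \emph{Algebraic curves over function fields I}. Izv. Akad. Nauk SSSR Ser. Mat. 32 (1968), 1191--1219.

\bibitem{pt} J. Pila, J. Tsimerman, \emph{The Andr\'e--Oort conjecture for the moduli space of abelian surfaces}. Compositio Math. 149 (2013), 204--216.

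\bibitem{sa} W. Sawin, \emph{An explicit lower bound for the unit distance problem}. arXiv:2605.20579.

\bibitem{se} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}. Publ. Math. IH\'ES 54 (1981), 123--201.

\bibitem{ts} J. Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal A_g$}. Ann. of Math. 187 (2018), 379--390.

\end{thebibliography}

\end{document}
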